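\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{mainthm}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\et}{\text{\'et}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\cyc}[1]{\langle #1\rangle}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\fcase}[1]{\smallskip\noindent\underline{\emph{#1}:}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
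\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Cohomological invariants of degree four and the group $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split simply connected simple algebraic group over a field of characteristic zero. We determine its cohomological invariants of degree $4$, modulo products of the Rost invariant with constants, together with the Chow group $\CH^3(BG)$. The main case is $E_8$: we prove that $\CH^3(BE_8)=0$, so that these products are the only normalized invariants of degree $4$. The proof controls the $\gamma$-filtration on the representation ring by means of theta series and $2$-adic modular forms.

As an application, over an algebraically closed field the fourth unramified cohomology of $BG$ vanishes for every such $G$.
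\end{abstract}

\maketitle

The \emph{Rost invariant} is the first cohomological invariant of torsors under a simply connected group. Let $G$ be split, simple and simply connected over a field $k$, and write $\Inv^d(G)$ for the group of natural maps
\[
H^1(K,G)\to H^d(K,\Q/\Z(d-1)),\qquad K/k \text{ a field extension},
\]
that vanish on the trivial torsor. This group is zero for $d\le 2$. By Rost's theorem \cite{GMS}, $\Inv^3(G)$ is cyclic, with a canonical generator $r_G$.

Beyond degree $3$, the invariants have been classified one group and one prime at a time. Serre treated $G_2$ and $F_4$ at the prime $2$ in \cite{GMS}. Garibaldi's memoir \cite{Ga09} covers, among others, $F_4$, $E_6$ and $E_7$ at $3$, $E_8$ at $5$ and, following Rost, spin groups of small rank. These results rest on explicit descriptions of the torsors. No comparable description is available for $E_8$ at the prime $2$, and the classification of its invariants has remained open, to our knowledge even in degree $4$.

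In this paper we solve the problem in degree $4$. Groups of type $A$ or $C$ have no non-trivial torsors over fields, so we leave them aside.

\begin{mainthm}
Let $G$ be a split simply connected simple group, not of type $A$ or $C$, over a field $k$ of characteristic zero. There is an exact sequence
\[
k^\times\xrightarrow{\;a\mapsto (a)\cup r_G\;}\Inv^4(G)\xrightarrow{\;\partial\;}\CH^3(BG)\to 0,
\]
and $\CH^3(BG)$ is given by the table
\[
\begin{array}{c||c|c|c|c}\hline
G&\Spin_7,\ \Spin_9,\ \Spin_{10},\ E_7&\Spin_8&E_6&\Spin_n\ (n\ge 11),\ G_2,\ F_4,\ E_8\\ \hline
\CH^3(BG)&\Z/2&(\Z/2)^2&\Z/3&0\\ \hline
\end{array}
\]
In particular, every element of $\Inv^4(E_8)$ equals $(a)\cup r_{E_8}$ for some $a\in k^\times$.
\end{mainthm}

The exact sequence is established in \S\ref{seq.sec}. It is the weight $3$ counterpart of the approach to degree $3$ invariants in \cite{EKLV} and \cite{Me16}. In \S\ref{bounds.sec} we bound $\CH^3(BG)$ from below using the center of $G$, and from above using the second quotient of the $\gamma$-filtration on the representation ring. The comparison of this quotient with the topological filtration is a technique of Karpenko \cite{Kar}. For $G_2$ and $\Spin_7$ over $\C$, the entries of the table are contained in Guillot's work on Chow rings \cite{Gu}.

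Section~\ref{E8.sec} treats $E_8$. To a homomorphism from the second $\gamma$-quotient to $\Z/2$ we attach a power series. Katz's theory of divided congruences \cite{Katz} shows that this series is a modular form mod $2$, and the duplication formula for theta functions then determines it. The Adams operations involved were computed by machine by Davis \cite{Da}, for use in homotopy theory; we do not need those computations. The remaining types are handled in \S\ref{other.sec}.

Finally, in \S\ref{nr.sec} we show that the unramified cohomology of $BG$ over an algebraically closed field vanishes in degree $4$. The corresponding statement is due to Bogomolov \cite{Bo} in degree $2$, and to Merkurjev \cite{Me02} and Garibaldi \cite{Ga06} in degree $3$. We do not determine the invariants of $E_8$ of degree $5$ or more.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{prelim.sec}

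Throughout, $k$ has characteristic zero. Unless we say otherwise, $G$ is as in the Theorem, with split maximal torus $T$, weight lattice $\La$ and Weyl group $W$. The algebra $\Sym(\La)^W$ is zero in degrees $1$ and $3$. In degree $2$ it is generated by the quadratic form $Q$ with value $1$ on short coroots.

We abbreviate $H^d(K):=H^d(K,\Q/\Z(d-1))$. We use freely the norm residue theorem and the resulting comparison of motivic and \'etale motivic cohomology \cite{Vo11}. For instance, the $2$-torsion subgroup of $H^d(K)$ is $H^d(K,\Z/2)$.

\subsection{The classifying variety}\label{BG}
Choose a representation of $G$ with an invariant open subset $U$, whose complement has large codimension, such that $U\to X:=U/G$ is a $G$-torsor over a smooth quasi-projective variety. By definition $\CH^i(BG)=\CH^i(X)$ in the range that concerns us \cite{To}. A theorem of Totaro \cite[Part~1, App.~C]{GMS} says that evaluation at the generic fiber of $U\to X$ gives an isomorphism
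\begin{equation}\label{totaro}
H^d(k)\oplus\Inv^d(G)\simeq H^0\big(X,\mathcal H^d(\Q/\Z(d-1))\big).
\end{equation}
In particular, an invariant that vanishes on this generic torsor is zero.

If $\theta$ is an invariant of degree $4$ of $\mu_n\times G$, then
\begin{equation}\label{mun}
\theta(t,E)=\theta(1,E)+(t)\cup\theta'(E)\qquad\text{for } t\in K^\times,\ E\in H^1(K,G),
\end{equation}
where $\theta'$ is a unique invariant of $G$ of degree $3$, not necessarily normalized, and $n\theta'=0$. Indeed, for an indeterminate $t$, the class $\theta(t,E)\in H^4(K(t))$ is unramified away from $0$ and $\infty$. One takes for $\theta'(E)$ its residue at $0$ and then specializes $t$; compare \cite[\S2]{Ga09}.

\subsection{The topological filtration}\label{top}
For a smooth quasi-projective variety $Y$, let $\tau^i(Y)\subset K_0(Y)$ be the filtration by codimension of support. The natural surjection
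\[
\CH^i(Y)\to\tau^i(Y)/\tau^{i+1}(Y),
\]
followed by the Chern class $c_i$, is multiplication by $(-1)^{i-1}(i-1)!$ \cite[Ex.~15.3.6]{Fu}. So this surjection is bijective for $i\le2$. For $y\in K_0(Y)$ of rank zero, $\gamma^i(y)$ lies in $\tau^i(Y)$ and its class is the image of $c_i(y)$; see \cite[\S2]{Kar}.

\begin{lem}\label{BGQ}
If $H^3(Y,\Z(2))=0$, then $\CH^3(Y)\to\tau^3(Y)/\tau^4(Y)$ is an isomorphism.
\end{lem}

\begin{proof}
In the Brown--Gersten--Quillen spectral sequence, the differentials arriving at $\CH^3(Y)$ start from $H^1(Y,\mathcal K_2)=H^3(Y,\Z(2))$ and from $H^0(Y,\mathcal K_1)$. The latter group consists of permanent cycles, because units come from $K_1(Y)$.
\end{proof}

Like the Chow groups, the filtered ring $K_0(X)/\tau^4(X)$ is independent of $U$ and functorial in the group; see \cite{KM}.

\subsection{The representation ring}\label{rep}
Let $I$ be the augmentation ideal of $R(G)=\Z[\La]^W$, and let $\gamma^i(G)$ denote the $\gamma$-filtration on $R(G)$. For $V\in R(G)$ put $\bar V:=V-\dim V\in I$. A representation $V$ has trivial determinant, so $\sum_{i\ge1}\gamma^i(\bar V)=\det V-1=0$. Hence $I=\gamma^2(G)$ and $I^2\subset\gamma^4(G)$. We set
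\[
\Gamma(G):=I/\gamma^3(G).
\]
On this group, the second $\gamma$-quotient, the Adams operation $\psi^a$ acts as $a^2$ and $\la^a$ acts as $(-1)^{a-1}a$, for $a\ge1$ \cite[Ch.~III]{FL}. Writing $[V]$ for the class of $\bar V$, we therefore have in $\Gamma(G)$:
\begin{equation}\label{rules}
[VV']=\dim V\cdot[V']+\dim V'\cdot[V],\qquad [\la^jV]=\binom{\dim V-2}{j-1}[V].
\end{equation}
Thus generators of $R(G)$ as a $\la$-ring give generators of the group $\Gamma(G)$. Such generators are the vector and (half-)spin representations for $\Spin_n$, and the fundamental representations of dimensions $7$ for $G_2$; $26$, $52$ for $F_4$; and $56$, $133$, $912$ for $E_7$ \cite{Gu:la}.

The \emph{Dynkin index} $N(V)\in\Z$ is characterized by the equality $c_2(V)=-N(V)Q$ in $\CH^2(BT)=\Sym^2(\La)$; see \cite[Part~2]{GMS} or \cite[\S2]{GZ}. The gcd $N(G)$ of these numbers is $2$ for $\Spin_n$ and $G_2$, $6$ for $F_4$ and $E_6$, $12$ for $E_7$, and $60$ for $E_8$. We put
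\[
J:=\{y\in I\mid N(y)=0\}.
\]

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Invariants of degree $4$ and cycles of codimension $3$}\label{seq.sec}

Fix a point $x_0\in X(k)$ in the image of $U(k)$. A tilde over a cohomology group of $X$ denotes the kernel of restriction to $x_0$.

\begin{lem}\label{etale}
We have:
\begin{enumerate}
\item $\Ht^3_\et(X,\Z(2))=0$ and $\Ht^4_\et(X,\Z(2))=\Z\cdot Q$;
\item $\Ht^5_\et(X,\Z(3))=k^\times\cup Q$ and $\Ht^6_\et(X,\Z(3))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We compute first with $\Q$-coefficients, where the \'etale and Zariski groups agree. Let $B\supset T$ be a Borel subgroup. Pull-back from $X$ to $U/T$ is injective: the map $U/T\to U/B$ is an affine bundle, and $U/B\to X$ is smooth and projective with fibers of Euler characteristic $|W|$. Its image is fixed by $W$, and for $j\le3$ we have
\[
H^i(U/T,\Q(j))=\bigoplus\nolimits_d\Sym^d(\La)\otimes H^{i-2d}(k,\Q(j-d)).
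\]
Since a non-zero multiple of $Q$ is a Chern class on $X$, it follows that
\begin{equation}\label{Qcoef}
\Ht^i(X,\Q(j))=H^{i-4}(k,\Q(j-2))\cup Q\qquad\text{for $j=2,3$ and all $i$.}
\end{equation}

Next we use $\Q/\Z$-coefficients. The space $BG(\C)$ is $3$-connected, and its group $H^4(BG(\C),\Z)$ is identified with $\Z\cdot Q$ by restriction to $T$. As $G$ is not symplectic, $\pi_4(G(\C))=0$ \cite{BS}, so $H_5(BG(\C),\Z)=0$ by the Hurewicz theorem. The comparison theorem and the Hochschild--Serre spectral sequence now give
\begin{equation}\label{QZcoef}
\Ht^i_\et(X,\Q/\Z(j))\simeq H^{i-4}(k,\Q/\Z(j-2))\qquad\text{for } i\le5.
\end{equation}

Take $j=2$ in the long exact sequence attached to $\Z\to\Q\to\Q/\Z$. We find that $\Ht^3_\et(X,\Z(2))=0$ and that $\Ht^4_\et(X,\Z(2))$ is the kernel of a map $\Q\cdot Q\to(\Q/\Z)\cdot Q$. Pulling back to $U/T$ shows that this map is the natural projection, because $Q$ is indivisible in $\Sym^2(\La)$. This proves (1).

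Cup product with the integral class $Q$ maps the long exact sequence for $k$ in weight $1$ to the one for $X$ in weight $3$, and induces \eqref{Qcoef} and \eqref{QZcoef}. Hence
\[
H^{i-4}_\et(k,\Z(1))\simeq\Ht^i_\et(X,\Z(3))\qquad\text{for } i=5,6;
\]
for $i=6$ we use here that $\Ht^6(X,\Q(3))=0$. The left side is $k^\times$ for $i=5$, and is zero for $i=6$ by Hilbert's Theorem 90.
\end{proof}

For a smooth variety $Y$, the cone of the map from the Zariski complex $\Z(j)$ to the direct image of its \'etale version has no cohomology sheaves in degrees $\le j+1$. Its cohomology sheaf in degree $j+2$ is $\mathcal H^{j+1}(\Q/\Z(j))$. For $j=2$ this gives $H^3(Y,\Z(2))=H^3_\et(Y,\Z(2))$ and the exact sequence of \cite{Kahn}:
\[
0\to\CH^2(Y)\to H^4_\et(Y,\Z(2))\to H^0\big(Y,\mathcal H^3(\Q/\Z(2))\big)\to0.
\]
Taking $Y=X$, we obtain from Lemma~\ref{etale} that
\begin{equation}\label{wt2}
H^3(X,\Z(2))=0\quad\text{and}\quad\CH^2(X)\subset\Z\cdot Q,
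\end{equation}
and that the image of $Q$ generates $\Inv^3(G)$.

\begin{prop}\label{seq}
There is a homomorphism $\partial\colon\Inv^4(G)\to\CH^3(BG)$, defined and natural for all linear algebraic groups. For $G$ as in the Theorem, it is surjective with kernel $k^\times\cup r_G$.
\end{prop}

\begin{proof}
For $j=3$, the description of the cone gives an exact sequence, natural in $Y$:
\[
H^5_\et(Y,\Z(3))\to H^0\big(Y,\mathcal H^4(\Q/\Z(3))\big)\to\CH^3(Y)\to H^6_\et(Y,\Z(3)).
\]
With $Y=X$ and \eqref{totaro}, the middle arrow defines $\partial$. Now pass to the kernels of restriction to $x_0$ and apply Lemma~\ref{etale}(2).
\end{proof}

\begin{cor}\label{inj}
Let $G'\subset G$ be two groups as in the Theorem such that $r_G$ restricts to $r_{G'}$. If $\Inv^4(G)\to\Inv^4(G')$ is injective, then so is $\CH^3(BG)\to\CH^3(BG')$. \qed
\end{cor}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounds for $\CH^3$}\label{bounds.sec}

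By homotopy invariance and localization in equivariant $K$-theory, the homomorphism of $\la$-rings $R(G)\to K_0(X)$ is surjective. As $\Pic X=0$, it maps $I$ onto $\tau^2(X)$. By \eqref{wt2}, it follows that $\CH^2(X)$ is freely generated by
\[
c:=N(G)\,Q
\]
and that the inverse image of $\tau^3(X)$ is $J$. In particular $\gamma^3(G)\subset J$. Using Lemma~\ref{BGQ} and \eqref{wt2} again, we get a surjection
\begin{equation}\label{Jmap}
J\twoheadrightarrow\tau^3(X)/\tau^4(X)=\CH^3(BG),\qquad y\mapsto\cyc{y}.
\end{equation}
It satisfies $c_3(y)=2\cyc{y}$ and kills $\gamma^4(G)$. Since $I^2\subset\gamma^4(G)$, the group $\gamma^3(G)$ is spanned modulo $\gamma^4(G)$ by the elements $\gamma^3(y)$ for $y\in I$. Moreover, $c_3$ is additive on $R(G)$ because $c_1=0$. Therefore \eqref{Jmap} sends $\gamma^3(G)$ onto the subgroup generated by the classes $c_3(V)$ of irreducible representations.

\begin{lem}\label{c3}
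If $V$ is irreducible and self-dual, then $c_3(V)=0$ in $\CH^3(BG)$.
\end{lem}

\begin{proof}
If $V$ is symplectic, this holds because $\CH^3(B\Sp_{2n})=0$.

For an orthogonal bundle $E$ on a smooth variety $Y$, let $w_2(E)\in H^2_\et(Y,\Z/2)=H^2(Y,\Z/2(2))$ be its second Stiefel--Whitney class \cite{EKV}. We claim that
\begin{equation}\label{w2}
c_1(E)c_2(E)+c_3(E)=\tilde\beta\Sq^2\Sq^1w_2(E)\quad\text{in }\CH^3(Y),
\end{equation}
where the $\Sq^i$ are the motivic Steenrod squares \cite{Vo03} and $\tilde\beta$ is the integral Bockstein. It suffices to treat the universal bundle. One has
\[
\CH^*(B\mathrm{O}_n)=\Z[c_1,\dots,c_n]/(2c_i : i\text{ odd})
\]
by \cite{To,MV}. Hence both sides of \eqref{w2} are torsion, and torsion classes are detected on the diagonal subgroup $\mu_2^n$.

On $B\mu_2^n$, let $u_i\in H^1(-,\Z/2(1))$ be the tautological classes and $v_i=\tilde\beta u_i$. Then $w_2=\sum_{i<j}u_iu_j$, so $\Sq^1w_2=\sum_{i\ne j}u_iv_j$. Since $\Sq^2u_i=0$, $\Sq^1v_j=0$ and $\Sq^2v_j=v_j^2$, the right side of \eqref{w2} is $\sum_{i\ne j}v_iv_j^2=c_1c_2-3c_3$. The claim follows.

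Finally, $H^2_\et(X,\Z/2)=H^2(k,\Z/2)$ because $BG(\C)$ is $3$-connected. So on $X$ the right side of \eqref{w2} is pulled back from $\operatorname{Spec}k$, and is zero.
\end{proof}

\begin{prop}\label{upper}
If $-1\in W$, then $\CH^3(BG)$ is a quotient of $(J/\gamma^3(G))\otimes\F_2$. In particular, it is an $\F_2$-vector space of dimension at most
\[
\dim\Hom(\Gamma(G),\F_2)-1.
\]
\end{prop}

\begin{proof}
All representations are self-dual, so $c_3$ vanishes on $R(G)$ by Lemma~\ref{c3}. Hence \eqref{Jmap} kills both $\gamma^3(G)$ and $2J$. The last claim holds because $\Gamma(G)\simeq\Z\oplus J/\gamma^3(G)$.
\end{proof}

For the lower bound, let $Z$ be the center of $G$, and let $\chi_V\in Z^*$ be the central character of an irreducible representation $V$. Define an additive map
\[
\e\colon R(G)\to Z^*,\qquad\e(V):=\frac{N(V)}{N(G)}\,\chi_V\quad\text{for irreducible }V.
\]
For a subgroup $\mu_n\subset Z$, let $m\colon\mu_n\times G\to G$ be the multiplication. We have $\CH^*(B(\mu_n\times G))=\CH^*(BG)[h]/(nh)$, where $h=c_1(L)$ for the standard character $L$ of $\mu_n$.

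\begin{prop}\label{lower}
Let $y\in J$. If $k$ is algebraically closed, the coefficient of $h$ in $m^*\cyc{y}$ is $\e(y)|_{\mu_n}\cdot c\in\CH^2(BG)/n$. Over any $k$, the map $\e$ induces a homomorphism $\e\colon\CH^3(BG)\to Z^*$.
\end{prop}

\begin{proof}
The second claim follows from the first, since $Z$ is generated by subgroups of the form $\mu_n$. So let $k$ be algebraically closed.

As a classifying variety for $\mu_n\times G$ take $X\times Y$, where $Y$ is the complement of the zero section in a line bundle of degree $\pm n$ on a large projective space. The Gysin sequence and \eqref{wt2} give $H^3(X\times Y,\Z(2))=k^\times/k^{\times n}=0$. By Lemma~\ref{BGQ}, we may compute $m^*\cyc{y}$ in $\tau^3/\tau^4$.

If $\chi_V$ restricts to $L^j$, then
\[
m^*\bar V=\bar V+\bar V(L^j-1)+\dim V\cdot(L^j-1).
\]
The middle term lies in $\tau^3$ and has class $j\,(N(V)/N(G))\,c\,h$. Summing over the constituents of $y$, we write accordingly $m^*y=y+y'+y''$. The element $y''$ lies in $\tau^3$ because the others do. It is pulled back from $Y$, and restriction to $x_0\times Y$ shows that it comes from $\tau^3(Y)$. So its class is a multiple of $h^3$, and only $y'$ contributes to the coefficient of $h$.
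\end{proof}

\begin{ex}\label{center.eg}
For $\Spin_n$, write $V$ for the vector representation and $S$ or $S^\pm$ for the (half-)spin representations. Then $N(V)=2$ and $N(S)=\frac14\dim S$. For exceptional groups, write $V_d$ for the irreducible representation of dimension $d$. The following elements lie in $J$, and in each case their images under $\e$ generate $Z^*$:
\[
\begin{array}{c||c|c|c|c}\hline
G&\Spin_7&\Spin_8&E_6&E_7\\ \hline
y&\bar S-\bar V&\bar S^{\pm}-\bar V&V_{27}-V_{27}^\vee&\bar V_{133}-3\bar V_{56}\\ \hline
\end{array}
\]
In the last two columns we used $N(V_{27})=6$, $N(V_{56})=12$ and $N(V_{133})=36$.
\end{ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Theta series and the $\gamma$-filtration for $E_8$}\label{E8.sec}

In this section $G$ has type $E_8$, so $\La$ is the even unimodular lattice of rank $8$. We prove:

\begin{thm}\label{E8}
The group $\Hom(\Gamma(E_8),\F_2)$ has order $2$. Consequently, $\CH^3(BE_8)=0$.
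\end{thm}

Put $M:=I/I^2$. It is a free abelian group of rank $8$, since $R(G)$ is a polynomial ring. We now write $[\chi]$ for the class of $\bar\chi$ in $M$; the first rule in \eqref{rules} still holds. The operations $\psi^a$ and $\la^2$ act additively on $M$, and $\psi^2=-2\la^2$ there.

Let $D\colon M\to\F_2$ be a homomorphism that factors through $\Gamma(G)$. By \S\ref{rep},
\begin{equation}\label{Dprop}
D\circ\la^2=0\qquad\text{and}\qquad D\circ\psi^a=D\quad\text{for odd }a>0.
\end{equation}
Let $s_n:=\sum_{(v,v)=2n}e^v\in R(G)$ be the sum over the $n$-th shell of $\La$, and form the series
\[
F(q):=\sum_{n\ge1}[s_n]\,q^n\in M[[q]]\qquad\text{and}\qquad f:=D(F)\in\F_2[[q]].
\]
We first show that $f$ determines $D$. We then translate the two conditions in \eqref{Dprop} into properties of $f$.

\begin{lem}\label{shells}
The elements $[s_n]$ generate $M$.
\end{lem}

\begin{proof}
The group $M$ is generated by the classes of the orbit sums $o_v$, for dominant weights $v\ne0$. We show by induction on $(v,v)$ that $[o_v]$ is a combination of the $[s_n]$.

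If $v$ is not fundamental, write $v=v'+v''$ with $v',v''$ dominant and non-zero. Then $v'$ and $v''$ are shorter than $v$, and $o_{v'}o_{v''}-o_v$ is a combination of orbit sums of vectors shorter than $v$. So the induction hypothesis applies.

The fundamental weights have the pairwise distinct norms $2$, $4$, $6$, $8$, $12$, $14$, $20$, $30$. Hence, if $v$ is fundamental of norm $2n$, then $s_n-o_v$ is a sum of orbit sums of the kind just treated.
\end{proof}

For a power series $g$, let $g^{\odd}$ and $g^{\even}$ be the sums of its terms of odd and even degree. Let $\Delta\in\F_2[[q]]$ be the reduction of the cusp form $q\prod(1-q^n)^{24}$. By Jacobi's identity,
\[
\Delta=\sum_{j\ge0}q^{(2j+1)^2}\equiv\sum_{n\text{ odd}}\sigma_3(n)q^n\pmod 2.
\]

\begin{lem}\label{dup}
We have $f^2=\Delta\cdot f^{\odd}$.
\end{lem}

\begin{proof}
Put $\Theta(q):=\sum_{v\in\La}q^{(v,v)/2}e^v$. Its augmentation is the Eisenstein series $E(q)=1+240\sum\sigma_3(n)q^n$. Substituting $v=v'+v''$ and $w=v'-v''$, we get
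\[
\Theta(q^2)^2=\sum_{v\in\La}\vartheta_v(q)\,q^{(v,v)/2}e^v,\qquad\text{where }\vartheta_v(q):=\sum_{w\in v+2\La}q^{(w,w)/2}.
\]
The group $W$ has three orbits on $\La/2\La$: zero, the $120$ classes with $(v,v)/2$ odd, and the remaining $135$ classes. On these orbits, $\vartheta_v$ equals respectively
\[
E(q^4),\qquad A:=\frac{E^{\odd}}{120}=2\sum_{n\text{ odd}}\sigma_3(n)q^n,\qquad B:=\frac{E^{\even}(q)-E(q^4)}{135}.
\]
The coefficients of $B$ are integers divisible by $16$. Passing to $M[[q]]$, we obtain
\[
2E(q^2)F(q^2)=\big(E(q^4)-B\big)\,\psi^2F(q^4)+A\,F^{\odd}(q)+B\,F^{\even}(q).
\]
As $M$ is torsion-free and $\psi^2=-2\la^2$, we may divide by $2$ and then apply $D$. The first term on the right vanishes by \eqref{Dprop}, and the last because $B/2$ is even. What remains is $f(q^2)=\Delta\cdot f^{\odd}$.
\end{proof}

Modular forms below are holomorphic, of level one, and have rational $q$-expansions. The next lemma is a consequence of Katz's work on divided congruences.

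\begin{lem}\label{katz}
Let $h_1,\dots,h_r$ be modular forms of weights $k_1,\dots,k_r$. Suppose that for every odd $a>0$ the series $\sum a^{k_i}h_i$ has $2$-integral coefficients, and that its reduction mod $2$ does not depend on $a$. Then this reduction lies in $\F_2[\Delta]$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the ring of generalized $2$-adic modular functions of full level $3$ over $\Z_2[\zeta_3]$, with fixed Weil pairing and holomorphic at the cusps. We use the following facts from \cite[\S\S1--2]{Katz}.
\begin{enumerate}
\item The ring $\mathcal V$ is flat over $\Z_2$ and carries commuting actions of $\Z_2^\times$ and $\SL_2(\Z/3)$.
\item A modular form of weight $\kappa$ defines an element of $\mathcal V[1/2]$ with the same $q$-expansion. This element is fixed by $\SL_2(\Z/3)$, and $a\in\Z_2^\times$ acts on it by $a^\kappa$.
\item The quotient $\mathcal V/2\mathcal V$ is the coordinate ring of the Igusa tower. This is a pro-\'etale $\Z_2^\times$-torsor over the complement of the supersingular locus in the complete modular curve $X(3)_{\F_4}$.
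\item The $q$-expansion map is injective on $\mathcal V/2\mathcal V$, by Igusa's irreducibility theorem.
\end{enumerate}
By (1) and (4), the element $h=\sum h_i$ belongs to $\mathcal V$. By continuity, the hypothesis holds for all $a\in\Z_2^\times$. So (2) and (4) show that $h$ mod $2$ is fixed by $\Z_2^\times\times\SL_2(\Z/3)$. By (3), it is a regular function on the projective $j$-line minus the supersingular point $j=0$, that is, a polynomial in $1/j$ over $\F_4$. The $q$-expansion of $1/j$ reduces to $\Delta=q+\cdots$, and the polynomial has coefficients in $\F_2$ because the reduction of $h$ does.
\end{proof}

\begin{lem}\label{modular}
The series $f$ is a polynomial in $\Delta$.
\end{lem}

\begin{proof}
Let $\mathcal S$ be the algebra of $W$-invariant polynomial functions on $\La\otimes\Q$. Its generators have degrees $d=2,8,12,14,18,20,24,30$. Using the inner product, view a polynomial $P$ also as a differential operator $P(\nabla)$. The pairing $\{P,P'\}:=(P(\nabla)P')(0)$ is positive definite. For each of the eight degrees $d$, choose a non-zero $P_d\in\mathcal S$ of degree $d$ that is orthogonal to $\mathcal S_+^2$.

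For $d>2$, the polynomial $P_d$ is harmonic. Indeed, its Laplacian is invariant, and it is orthogonal to every $P'\in\mathcal S$ of degree $d-2$ because $\{P_d,(x,x)P'\}=0$.

For $\chi=\sum m_ve^v\in R(G)$, put
\[
\ell_d(\chi):=\sum m_vP_d(v).
\]
This is the pairing of $P_d$ with the Taylor series of $x\mapsto\sum m_ve^{(v,x)}$. Hence $\ell_d$ vanishes on $I^2$ and defines a non-zero element of $\Hom(M,\Q)$. Clearly $\ell_d\circ\psi^a=a^d\ell_d$. So the eight functionals $\ell_d$ are linearly independent and form a basis of $\Hom(M,\Q)$.

The series $g_d:=\ell_d(F)=\sum_vP_d(v)q^{(v,v)/2}$ is, for $d>2$, a theta series with harmonic coefficients. It is therefore a modular form of weight $d+4$ \cite[Ch.~3]{Eb}. The series $g_2$ is a multiple of $q\,dE/dq$.

Lift $D$ to $\tilde D\colon M\to\Z$, and write $\tilde D=\sum t_d\ell_d$ with $t_d\in\Q$. For odd $a>0$, the series
\begin{equation}\label{twist}
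\sum\nolimits_da^{d+4}t_dg_d=a^4\tilde D(\psi^aF)
\end{equation}
has integer coefficients, and it reduces to $f$ by \eqref{Dprop}.

By \cite[\S2.1, Th.~5]{Se}, $t_2g_2$ is a $2$-adic modular form of weight $6$. This means that it is the uniform $2$-adic limit of modular forms $h_j$ whose weights $k_j$ tend to $6$ in $\Z_2$. For $j$ large, we therefore have
\[
a^{k_j}h_j\equiv a^6t_2g_2\pmod{2\Z_2[[q]]}
\]
for all odd $a$ simultaneously. Replace the term $d=2$ of \eqref{twist} by $a^{k_j}h_j$ and apply Lemma~\ref{katz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{E8}]
By Lemma~\ref{modular}, $f=P(\Delta)$ for some $P\in\F_2[x]$, and $P(0)=0$. Only odd powers of $q$ occur in $\Delta$, so $f^{\odd}=P^{\odd}(\Delta)$. Lemma~\ref{dup} now reads
\[
P(x)^2=x\,P^{\odd}(x).
\]
Comparing degrees, we find that $P=0$ or $P=x$. By Lemma~\ref{shells}, there are at most two possibilities for $D$. The reduction of $N/60$ is a non-zero one. The second claim follows from Prop.~\ref{upper}.
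\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The remaining types}\label{other.sec}

We now complete the proof of the Theorem. The decompositions of representations used below can be found in \cite{MP} and \cite{Sl}.

\begin{lem}\label{E7}
Every homomorphism $D\colon\Gamma(E_7)\to\F_2$ vanishes on $[V_{912}]$.
\end{lem}

\begin{proof}
Write $R(E_7)=R^0\oplus R^1$ according to the central character, and put $a=V_{56}$, $b=V_{912}$. The ring $R(E_7)$ is a polynomial ring in $a$, $\la^2a$, $\la^3a$, $\la^4a$, $V_{133}$, $\la^2V_{133}$ and $b$. So $R^1$ is generated over $R^0$ by $a$, $\la^3a$ and $b$. Newton's formula $3\la^3a=a(\la^2a-\psi^2a)+\psi^3a$ then shows that
\begin{equation}\label{psi5}
\psi^5a=f_1\,a+f_2\,\psi^3a+f_3\,b\qquad\text{for some } f_1,f_2,f_3\in R^0[1/3].
\end{equation}
We determine the parities of the numbers $\dim f_j$.

Consider the subgroup $\SL_8/\mu_2$ of $E_7(\C)$, and in it the class $g$ of the scalar $e^{2\pi i/8}$. The element $g^2$ generates the center of $E_7$. Hence all roots take the values $\pm1$ on $g$, and $\dim f_j\equiv f_j(g)\bmod 2$. If $Y$ is the standard representation of $\SL_8$, then $a$ and $b$ restrict to $a_0+a_0^\vee$ and $b_0+b_0^\vee$, where
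\[
a_0=\la^2Y,\qquad b_0=\Sym^2Y+\la^3Y\cdot Y^\vee-\la^2Y=\psi^2Y+\la^3Y\cdot Y^\vee.
\]
These have dimensions $28$ and $36+420$, and $g$ acts on both by $i$.

For $x$ diagonal of trace zero, expand $\chi(g\exp x)$ as a series in the power sums $p_2,\dots,p_8$ of $x$. For $d=3,5,7$, let $2i\,n_d(\chi)$ be the coefficient of the monomial $p_d/d!$. The characters of $Y$, $\la^2Y$ and $\la^3Y$ at $\exp x$ contain this monomial with coefficients $1$, $8-2^{d-1}$ and $28-2^{d+2}+3^{d-1}$. Dualizing changes the sign. This gives:
\[
\begin{array}{c||c|c|c}\hline
d&3&5&7\\ \hline
n_d(a)&4&-8&-56\\
n_d(b)&-8&-176&2032\\ \hline
\end{array}
\]
Moreover $n_d(\psi^3a)=-3^dn_d(a)$ and $n_d(\psi^5a)=5^dn_d(a)$. Since $a$, $\psi^3a$ and $b$ vanish at $g$, equation \eqref{psi5} yields
\[
5^d=f_1(g)-3^df_2(g)+\frac{n_d(b)}{n_d(a)}\,f_3(g)\qquad\text{for } d=3,5,7.
\]
The unique solution is $f_1(g)=-1125$, $f_2(g)=-100/3$, $f_3(g)=-175$.

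Now apply $D$ to \eqref{psi5}, using \eqref{rules} and the fact that $\dim a$ and $\dim b$ are even. We obtain $D[a]=D[a]+D[b]$.
\end{proof}

\begin{lem}\label{spin}
For $n\ge10$, the restriction $\CH^3(B\Spin_n)\to\CH^3(B\Spin_{n-2})$ is injective.
\end{lem}

\begin{proof}
By Cor.~\ref{inj}, it suffices to show that an invariant $\theta\in\Inv^4(\Spin_n)$ is zero if it vanishes on $\Spin_{n-2}$. Let $E$ be the generic torsor, over $K=k(X)$, and let $\varphi$ be the twist by $E$ of the split quadratic form $\varphi_0$. The stabilizer of a non-zero isotropic vector is an extension of $\Spin_{n-2}$ by a unipotent group. Hence $\theta(E)$ vanishes over every field where $\varphi$ is isotropic.

If $n=10$, then $\varphi$ is a $10$-dimensional form in $I^3K$, so it is already isotropic by a theorem of Pfister.

Let $n\ge11$. The class $\theta(E)$ dies in a quadratic extension, so it lies in the kernel of $H^4(K,\Z/2)\to H^4(K(\varphi),\Z/2)$. For forms of dimension greater than $8$, this kernel is zero unless $\varphi$ is a neighbor of an anisotropic $4$-fold Pfister form \cite{KRS}.

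Suppose that $\varphi$ is such a neighbor, with complementary form $\varphi'$. Then $\dim\varphi'\le5$ and $\varphi\equiv-\varphi'\bmod I^4K$. The Witt class $\varphi'+\varphi_0$ lies in $I^3K$ and is represented by a form of dimension at most $6$, so it is zero by the Arason--Pfister theorem. Therefore $e_3(\varphi-\varphi_0)=0$. But this class is the Rost invariant of the generic torsor, which is not zero. We conclude that $\theta(E)=0$, and so $\theta=0$.
\end{proof}

\begin{proof}[Proof of the Theorem]
The exact sequence is Prop.~\ref{seq}, and the case $E_8$ is Th.~\ref{E8}.

\fcase{Type $G_2$} The group $\Gamma(G_2)$ is cyclic, so Prop.~\ref{upper} gives $\CH^3(BG_2)=0$.

\fcase{Type $F_4$} Put $a=V_{26}$ and $b=V_{52}$. We have
\[
\la^3a=V_{273}+V_{1053}+V_{1274},\quad ab=a+V_{273}+V_{1053},\quad\la^2b=b+V_{1274},
\]
where $V_{1053}$ is the Cartan product of $a$ and $b$. Thus $\la^3a=ab-a+\la^2b-b$. By \eqref{rules}, this gives $225[a]=75[b]$ in $\Gamma(F_4)$. So $\Gamma(F_4)\otimes\F_2$ is cyclic, and $\CH^3(BF_4)=0$.

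\fcase{Type $E_6$} The map $H^1(K,\mu_3\times F_4)\to H^1(K,E_6)$ is onto for every $K$, and $r_{E_6}$ restricts to $r_{F_4}$ \cite{Ga01}. Let $\theta\in\Inv^4(E_6)$. By the previous case, after subtracting an element of $k^\times\cup r_{E_6}$ we may assume that $\theta$ vanishes on $F_4$. Then $\theta$ is determined by the invariant $\theta'$ in \eqref{mun}.

The invariant $\theta'$ is normalized, because $\mu_3$ lies in a split torus of $E_6$. So it belongs to the $3$-torsion of $\Inv^3(F_4)\simeq\Z/6$. Hence $\CH^3(BE_6)$ has order at most $3$, and it maps onto $\Z/3$ by Example~\ref{center.eg}.

\fcase{Type $E_7$} By Lemma~\ref{E7}, $\Gamma(E_7)\otimes\F_2$ is spanned by $[V_{56}]$ and $[V_{133}]$. Prop.~\ref{upper} and Example~\ref{center.eg} give $\CH^3(BE_7)\simeq\Z/2$.

\fcase{Types $B$ and $D$} For $n=7$ and $8$, Prop.~\ref{upper} and Example~\ref{center.eg} show that $\e\colon\CH^3(B\Spin_n)\to Z^*$ is an isomorphism. In particular,
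\[
z:=\cyc{\bar S^++\bar S^--2\bar V}\in\CH^3(B\Spin_8)
\]
has order $2$.

By Prop.~\ref{upper}, the group $\CH^3(B\Spin_9)$ is killed by $2$ and generated by $\cyc{\bar S-2\bar V}$. This class restricts to $z$, so the group is $\Z/2$ and injects into $\CH^3(B\Spin_8)$. Together with Lemma~\ref{spin}, this shows that $\CH^3(B\Spin_n)$ injects into $\CH^3(B\Spin_8)$ for every $n\ge9$.

It remains to find the image for $n\ge10$. Modulo $\gamma^3$, the group $J$ is generated by the elements $\bar S-\frac18(\dim S)\bar V$, where $S$ runs over the (half-)spin representations. The subgroup $\gamma^3$ contributes zero to $\CH^3(B\Spin_8)$, by Prop.~\ref{upper}. The displayed elements restrict to $\frac1{16}(\dim S)\,z$. This is $z$ for $n=10$ and zero for $n\ge11$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Application to unramified cohomology}\label{nr.sec}

In this section $k$ is algebraically closed. Then $k^\times$ is divisible and $r_G$ is torsion, so $\partial$ is an isomorphism.

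Noether's problem asks whether the field $k(V)^G$ is stably rational, where $V$ is a generically free representation of $G$. A non-zero unramified cohomology class of positive degree would give a negative answer. Our results rule out this obstruction in degree $4$.

\begin{prop}\label{nr}
For every simply connected simple group $G$ over $k$, we have
\[
H^4_{\mathrm{nr}}\big(k(V)^G/k,\Q/\Z(3)\big)=0.
\]
\end{prop}

\begin{proof}
An unramified class is the generic value of some $\theta\in\Inv^4(G)$, and all values of this invariant are then unramified over $k$ \cite[\S5]{BM}. By the Theorem, we need only consider $E_6$, $E_7$, and $\Spin_n$ for $7\le n\le10$. For $n=9$ and $10$, restriction to $\Spin_8$ is injective. So by \S\ref{other.sec} we may assume that $\e\colon\CH^3(BG)\to Z^*$ is injective.

Let $\mu_n\subset Z$, and write $m^*\theta$ as in \eqref{mun}. Its value on $(t,E)$ over $K(t)$ is unramified at $t=0$, so $\theta'=0$. Thus $m^*\theta$ is pulled back along the projection $\mu_n\times G\to G$. By naturality of $\partial$, the coefficient of $h$ in $m^*\partial\theta$ is zero. Prop.~\ref{lower} gives $\e(\partial\theta)=0$, and hence $\theta=0$.
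\end{proof}

The vanishing of $\Inv^4(E_8)$ also has a concrete meaning for quadratic forms.

\begin{ex}
Let $V$ be an orthogonal representation of $E_8$ whose Dynkin index is divisible by $120$. One can take $V=V_{248}\oplus V_{3875}$, of index $60+1500$. Let $\varphi$ be the invariant form, and let $\varphi_E$ be its twist by an $E_8$-torsor $E$ over $K/k$. We claim that the Witt class $\varphi_E-\varphi$ lies in $I^5K$.

The representation lifts to $\Spin(V)$, so this class lies in $I^3K$. Its Arason invariant is $\frac12N(V)\,r_{E_8}(E)$, which is zero because $r_{E_8}$ has order $60$. Thus $E\mapsto e_4(\varphi_E-\varphi)$ is an element of $\Inv^4(E_8)=0$. The claim follows from the isomorphisms $I^dK/I^{d+1}K\simeq H^d(K,\Z/2)$ of \cite{OVV}.
\end{ex}

\end{document}
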